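\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\Prob}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\title[The covering radius of unitary designs]{Transport to Haar measure and the sharp covering radius of unitary designs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\nu$ be a unitary $t$-design in dimension $d\ge2$. Measure the distance between unitaries $U$ and $V$ by half the length of the shortest arc containing the spectrum of $U^{-1}V$. We couple $\nu$ to Haar measure so that no point moves farther than $(1+o(1))\pi d^2/(d^2+4t)$, and we find designs that miss a ball of the same radius to leading order. Here $o(1)\to0$ as $d\to\infty$, uniformly in $t$. The strength needed to make every design an $\varepsilon$-net has order $d^2/\varepsilon$ in all dimensions. This closes the gap between $d^2$ and $d^{5/2}$ left by Oszmaniec, Sawicki and Horodecki.

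The moment operator may have an error of size $(c\varepsilon)^{d^2-1}$, which is optimal apart from the absolute constant $c$. For designs with a fixed relative error the extremal radius is $(1+o(1))\pi d^2/(d^2+2t)$. This second radius is also the sharp threshold for estimating an unknown unitary from $t$ queries.
\end{abstract}
\maketitle

\section{Introduction}

Let $d\ge2$, and let $G=PU(d)$ be the unitary group modulo scalars. Its dimension is $D=d^2-1$, and we denote its Haar probability measure by $\mu$. Let $\rho(U)$ be half the length of the shortest closed arc of the unit circle containing the spectrum of $U$, and put $\rho(U,V)=\rho(U^{-1}V)$. Equivalently, $\rho(U,V)$ is the minimum over real $s$ of the largest angle between $e^{is}Ux$ and $Vx$, where $x$ ranges over the unit sphere of $\mathbb C^d=\mathbb R^{2d}$. Hence $\rho$ is a bi-invariant metric on $G$, with values below $\pi$. The usual distances between unitary channels are functions of it:
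\[
 \min_s\norm{e^{is}U-V}_{\rm op}=2\sin(\rho/2),\qquad
 \norm{U\cdot U^*-V\cdot V^*}_\diamond=2\sin\min\{\rho,\pi/2\}.
\]
We write $B_r=\{U\in G:\rho(U)\le r\}$.

For an integer $t\ge1$ let $\HH_t$ be the space of homogeneous polynomials of degree $t$ in the entries of $U$. Let $\PP_t$ be the span of the functions $g_1\overline{g_2}$ with $g_1,g_2\in\HH_t$. Let $\Sigma_t\subset\PP_t$ be the cone of finite sums $\sum|g_j|^2$ with $g_j\in\HH_t$. Both consist of functions on $G$ and are invariant under translation. They contain the function $1$ and increase with $t$, because $\sum|U_{ij}|^2=d$. A probability measure $\nu$ on $G$ is a \emph{unitary $t$-design} if
\[
 \int_G p\,d\nu=\int_G p\,d\mu\qquad(p\in\PP_t).
\]
Throughout, $c$ and $C$ are positive absolute constants, and
\[
 r_t=\frac{\pi d^2}{d^2+2t},\qquad \eta_d=\sqrt{\frac{\log d}{d}} .
\]

\subsection{Covering radius and Wasserstein distance}
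The covering radius of $\nu$ is $\cov(\nu)=\max_{V\in G}\rho(V,\operatorname{supp}\nu)$. The support is an $\varepsilon$-net when $\cov(\nu)\le\varepsilon$. The distance $W_\infty(\nu,\mu)$ is the least $R$ for which some coupling of $\nu$ and $\mu$ is carried by $\{\rho(U,V)\le R\}$. Since $\mu$ has full support, $\cov(\nu)\le W_\infty(\nu,\mu)$.

Oszmaniec, Sawicki and Horodecki proved that a $t$-design is an $\varepsilon$-net once $t$ has order $d^{5/2}/\varepsilon$, up to logarithms \cite[Theorems~2 and~3]{OSH}. They showed that order $d^2$ is necessary for fixed $\varepsilon$, and that the dependence on $\varepsilon$ is essentially optimal for fixed $d$ \cite[Theorem~5]{OSH}. The correct order was left open. S{\l}owik, Reardon-Smith and Sawicki \cite{SRS} allowed a larger error in the design, with the same power $d^{5/2}$. Brakerski and Yuen \cite[Lemma~3.2]{BY} obtained a relaxed form of the net property for $t$ of order $d^2/\varepsilon^2$.

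We determine the order for all $d$ and $t$, and the leading constant as $d\to\infty$.

\begin{theorem}[Transport to Haar measure]\label{thm:exact}
Every unitary $t$-design $\nu$ satisfies
\begin{equation}\label{eq:upper}
 \cov(\nu)\le W_\infty(\nu,\mu)\le(1+C\eta_d)\,\frac{\pi d^2}{d^2+4t}.
\end{equation}
For every $d\ge2$ and $t\ge1$ there is a $t$-design $\nu$, given by finitely many points with equal weights, such that
\begin{equation}\label{eq:lower}
 \cov(\nu)\ge\max\{c,1-C\eta_d\}\,\frac{\pi d^2}{d^2+4t}.
\end{equation}
\end{theorem}

The radius in this theorem is $r_{2t}$. For $0<\varepsilon\le c$, the least $t$ for which every $t$-design is an $\varepsilon$-net is therefore comparable to $d^2/\varepsilon$. As $d\to\infty$ it is asymptotic to $\frac{d^2}4(\pi/\varepsilon-1)$. The coupling also controls the mass of every ball. If $R$ is the right hand side of \eqref{eq:upper}, then $\mu(B_{r-R})\le\nu(VB_r)\le\mu(B_{r+R})$ for all $V\in G$ and $r\ge R$.

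For $d=2$, a unitary $t$-design is an antipodal spherical $(2t+1)$-design on $S^3$. Yudin's bound for spherical designs \cite{Yudin} then gives $\cov(\nu)\le\pi/(t+2)$, while $r_{2t}=\pi/(t+1)$. For a fixed small $d\ge3$, Theorem~\ref{thm:exact} gives the extremal radius only up to an absolute factor.

\subsection{Approximate designs}
The spectral error of a probability measure $\nu$ on $G$ is
\[
 \lambda_t(\nu)=\norm{\int_G U^{\otimes t}\otimes\overline U^{\otimes t}\,d(\nu-\mu)(U)}_{\rm op}.
\]
The net property was proved for an error of size about $(\varepsilon^{3/2}/d)^{D}$ in \cite{OSH}, and about $(\varepsilon/\sqrt d)^{D}$ in \cite{SRS}. No power of $d$ is needed.

\begin{theorem}[Spectral error]\label{thm:spectral}
For every probability measure $\nu$ on $G$ and every $t\ge1$,
\[
 \cov(\nu)\le W_\infty(\nu,\mu)\le C\Bigl(\frac{d^2}{t}+\lambda_t(\nu)^{1/D}\Bigr).
\]
For $0<r\le1/4$ there is a probability measure $\nu$ with $\cov(\nu)\ge r$ and $\lambda_t(\nu)^{1/D}\le3r$ for all $t$.
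\end{theorem}

For example, suppose that the uniform measure on a set of gates has $\lambda_t\le1-\gamma$ at $t=\lceil Cd^2/\varepsilon\rceil$. The spectral error is submultiplicative under convolution. So the words of length $\lceil\gamma^{-1}D\log(C/\varepsilon)\rceil$ form an $\varepsilon$-net, and their distribution is within $\varepsilon$ of $\mu$ in $W_\infty$. For smoothing inequalities in $W_1$ on a fixed compact Lie group, see Borda \cite{Borda}.

We call $\nu$ a \emph{$t$-design with relative error $\delta$} if
\[
 (1-\delta)\int_Gp\,d\mu\le\int_Gp\,d\nu\le(1+\delta)\int_Gp\,d\mu\qquad(p\in\Sigma_t).
\]
Put $\Phi_\nu(X)=\int U^{\otimes t}X(U^*)^{\otimes t}\,d\nu(U)$. By Choi's theorem the condition says that $\Phi_\nu$ lies between $(1-\delta)\Phi_\mu$ and $(1+\delta)\Phi_\mu$ in the completely positive order. This is the definition of Brand\~ao, Harrow and Horodecki \cite{BHH}. Any fixed relative error below one still gives a net, but the leading constant changes.

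\begin{theorem}[Relative error]\label{thm:relative}
Fix $0<\delta<1$. The supremum of $\cov(\nu)$ over all $t$-designs with relative error $\delta$ is
\[
 \bigl(1+O_\delta(\eta_d)\bigr)\frac{\pi d^2}{d^2+2t},
\]
uniformly in $t\ge1$.
\end{theorem}

\subsection{Estimating an unknown unitary}
An \emph{estimator with $t$ queries} is a quantum algorithm that uses the channel of an unknown $U\in G$ exactly $t$ times and returns $\widehat U\in G$. Ancillas and intermediate operations are unrestricted. Inverse and controlled queries are not allowed. The estimator is \emph{parallel} if it applies $U^{\otimes t}\otimes I$ once and then measures.

Haah, Kothari, O'Donnell and Tang \cite{HKOT} proved that the number of queries needed for diamond distance $\varepsilon$ has order $d^2/\varepsilon$. The argument for Theorem~\ref{thm:relative} gives the constant and a sharp threshold.

\begin{theorem}[The threshold for estimation]\label{thm:estimation}
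Let $C\eta_d\le\eta<1$. There is a parallel estimator with $t$ queries such that, for every $U$,
\[
 \Prob\{\rho(U,\widehat U)\le(1+\eta)r_t\}\ge1-e^{-c\eta^2d}.
\]
If $U$ has law $\mu$, every estimator with $t$ queries satisfies
\[
 \Prob\{\rho(U,\widehat U)\le(1-\eta)r_t\}\le e^{-c\eta^4d^2}.
\]
\end{theorem}

Thus, for any fixed success probability in $(0,1)$, error $\varepsilon$ in the diamond norm costs $(\pi+o(1))d^2/\varepsilon$ queries as $d\to\infty$ and $\varepsilon\to0$. The first assertion also applies to designs with an additive error.

\begin{corollary}[Additive error]\label{cor:diamond}
Let $C\eta_d\le\eta<1$ and $\norm{\Phi_\nu-\Phi_\mu}_\diamond\le\delta$. There is a coupling of $\nu$ and $\mu$ under which the distance exceeds $(1+\eta)r_t$ with probability at most $\delta/2+e^{-c\eta^2d}$.
\end{corollary}

This is the setting of \cite[Lemma~3.2]{BY}, with $d^2/\varepsilon$ in place of $d^2/\varepsilon^2$. For a constant exceptional probability, the order $d^2/\varepsilon$ can also be obtained from \cite{HKOT} and the reduction to parallel strategies in \cite{BCDFP}.

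\subsection{Polynomial averages}
The upper bounds follow the method by which Mukherjee \cite[Section~1.2 and Theorem~1.3]{Muk} couples the positive and negative parts of a Laplace eigenfunction. One looks for a positive averaging operator of short range that annihilates the difference of the two measures. Their common average then supplies the coupling. In Theorem~\ref{thm:spectral} we also use his device of applying commuting averages in succession, with a geometrically decreasing remainder \cite[Section~6]{Muk}.

For an eigenfunction only one frequency has to be removed, and an average over a ball does this. For a design, $\nu-\mu$ may contain every frequency outside $\PP_t$. The kernel must then be a polynomial, so its support is all of $G$. In Section~\ref{sec:kernel} we construct a kernel that approximates the law of the principal $L$th root of a Haar unitary. Its degree is about $(L-1)d^2/2$ and its range is about $\pi/L$, which explains the value of $r_t$. Its tail lies below a second polynomial of small integral. This lets us remove the tail in Section~\ref{sec:transport}. Sections~\ref{sec:holes} and~\ref{sec:squares} prove the lower bounds, by showing that polynomials cannot concentrate on a smaller ball.

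\section{Averages concentrated near the identity}\label{sec:kernel}

We use one smoothing kernel on the line throughout. For $h>0$ and an integer $\ell\ge2$, let $X$ be a random variable with density proportional to $(\sin(ex/h)/(ex/h))^{2\ell}$. It is symmetric, and its characteristic function vanishes outside $[-\Omega,\Omega]$, where $\Omega=2e\ell/h$. We have $(\sin x/x)^{2\ell}\ge2/3$ for $|x|\le\ell^{-1/2}$, so the integral of this function is at least $\ell^{-1/2}$. Therefore
\begin{equation}\label{eq:window}
 \Prob\{|X|\ge y\}\le\frac{2\sqrt\ell}{2\ell-1}\Bigl(\frac h{ey}\Bigr)^{2\ell-1}
 \le e^{-\ell}(h/y)^3\qquad(y\ge h).
\end{equation}

We write $z_j=e^{i\theta_j}$ for the eigenvalues of $U$, and $\Delta(z)=\prod_{i<j}(z_j-z_i)$. For a $2\pi$-periodic function $w$ we put $\tr w(U)=\sum_jw(\theta_j)$. Weyl's integration formula states that a Haar unitary has the law of $W\operatorname{diag}(z)W^*$, where $W$ is a Haar unitary and $z$ is independent of $W$, with density $|\Delta(z)|^2/d!$ relative to normalized measure on the torus.

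\begin{lemma}\label{lem:kernel}
Let $t\ge1$ and $0<\beta\le1/2$, and put
\[
 R=r_t\Bigl(1+C\sqrt{d^{-1}\log(d/\beta)}\Bigr)^2
\]
with $C$ sufficiently large. There are class functions $k,q\in\Sigma_t$ such that
\begin{equation}\label{eq:kernel}
 \int_Gk\,d\mu=1,\qquad \int_Gq\,d\mu\le\beta,\qquad
 k\le q\ \text{ on }G\setminus B_R,\qquad \int_G\rho\,k\,d\mu\le2R.
\end{equation}
If $t$ is even, then $k$ and $q$ also belong to $\PP_{t/2}$.
\end{lemma}

Up to the choice of phase, $k$ will be the squared modulus of a sum of characters. Other kernels of this form were used for unitary estimation by Kahn \cite{Kahn} and by Yang, Renner and Chiribella \cite{YRC}.

\begin{proof}
Take $\ell=\lceil\log(C_0d/\beta)\rceil$ with a large absolute constant $C_0$, and set
\[
 \eta=3\sqrt{\ell/d},\qquad a=(1+\eta)^2r_t,\qquad h=\eta(1+\eta)r_t .
\]
Then $h\le a$ and $a+3h\le(1+3\eta)^2r_t\le R$. If $a+3h\ge\pi$, we can take $k=1$ and $q=0$. Assume $a+3h<\pi$ and put $L=\pi/a>1$. We have $2(2d+1)\Omega\le10e\,d\ell/h\le\pi d^2\eta^2/h$ and $1/a+\eta^2/h\le1/r_t$. Since $\pi d^2/r_t=d^2+2t$, this gives
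\begin{equation}\label{eq:budget}
 (L-1)d^2/2+(2d+1)\Omega\le t .
\end{equation}

We first construct $d$ polynomials in one variable. The function $\phi(\theta)=\Prob\{|\theta-X|\le a\}$ has spectrum in $[-\Omega,\Omega]$. By symmetry and \eqref{eq:window},
\[
 \phi(\theta)\ge\tfrac13\quad(|\theta|\le a),\qquad
 \phi(\theta)\le e^{-\ell}\Bigl(\frac h{|\theta|-a}\Bigr)^3
 \le\frac{27e^{-\ell}}{(1+|\theta|/a)^3}\quad(|\theta|\ge a+h).
\]
For $0\le j<d$ put
\[
 F_j(\theta)=e^{i(\Omega+jL)\theta}\phi(\theta),\qquad
 f_j(e^{i\theta})=\sum_{n\in\mathbb Z}F_j(\theta+2\pi n).
\]
By Poisson summation, $f_j$ is a polynomial whose exponents lie in $[jL,jL+2\Omega]$.

Let $\sum|c_j|^2=1$, and write $F=\sum c_jF_j$ and $f=\sum c_jf_j$. The functions $e^{ijL\theta}$ are orthogonal on $[-a,a]$, so $\int_{-a}^a|F|^2\ge2a/9$. Also $|F|\le\sqrt d\,\phi$. Summing the tails of $\phi$ and using $a<\pi$, we get
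\[
 \bigl|f(e^{i\theta})-F(\theta)\mathbf 1_{\{|\theta|\le a+h\}}\bigr|
 \le C\sqrt d\,e^{-\ell}(1+|\theta|/a)^{-3}\qquad(|\theta|\le\pi).
\]
For large $C_0$ it follows that $\int_{-\pi}^\pi|f|^2\ge a/9$. Thus the span $E$ of the $f_j$ has dimension $d$. Since $de^{-\ell}\le1$, every $f\in E$ satisfies
\begin{equation}\label{eq:leak}
 \int_{a+h<|\theta|\le\pi}(1+|\theta|/a)|f|^2\,d\theta\le Ce^{-\ell}\int_{-\pi}^\pi|f|^2\,d\theta .
\end{equation}

Now define
\[
 g(U)=c_0\,\frac{\det[f_j(z_i)]}{\Delta(z)} .
\]
This is a symmetric polynomial in the eigenvalues, and hence a polynomial of the same degree in the entries of $U$. Choose $c_0$ so that $c_0\det[f_j(z_i)]=\det[v_j(z_i)]$ for a basis $v_j$ of $E$ that is orthonormal in $L^2(d\theta/2\pi)$. Expanding the determinant in Weyl's formula gives
\begin{equation}\label{eq:onepoint}
 \int_{U(d)}|g|^2\,dU=1,\qquad
 \int_{U(d)}\tr w(U)\,|g|^2\,dU=\sum_j\int_{-\pi}^\pi w|v_j|^2\,\frac{d\theta}{2\pi}
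\end{equation}
for bounded $w$.

To detect the tail, put $b(\theta)=2\Prob\{\dist(\theta-X,2\pi\mathbb Z)\ge a+2h\}$. This is a trigonometric polynomial of degree at most $\Omega$ with $0\le b\le2$. By \eqref{eq:window}, $b\le2e^{-\ell}$ for $|\theta|\le a+h$, and $b\ge1$ for $a+3h\le|\theta|\le\pi$. Set
\[
 k(U)=\int_0^{2\pi}|g(e^{is}U)|^2\,\frac{ds}{2\pi},\qquad
 q(U)=\int_0^{2\pi}\tr b(e^{is}U)\,|g(e^{is}U)|^2\,\frac{ds}{2\pi}.
\]
If $\rho(U)>R$, every $e^{is}U$ has an eigenangle with $a+3h\le|\theta|\le\pi$, so $q(U)\ge k(U)$. Equations \eqref{eq:leak} and \eqref{eq:onepoint} give $\int k\,d\mu=1$ and $\int q\,d\mu\le Cde^{-\ell}\le\beta$. With $w(\theta)=|\theta|\mathbf 1_{\{|\theta|>a+h\}}$ on $[-\pi,\pi]$, we have $\rho(U)\le a+h+\tr w(U)$. The same two equations give $\int\rho\,k\,d\mu\le a+h+Cde^{-\ell}a\le2R$. This proves \eqref{eq:kernel}.

It remains to count degrees. The Newton polytope $\mathcal N(\cdot)$ of a polynomial in $z$ is the convex hull of its exponents, and Newton polytopes add under multiplication. The polytope $\Pi=\mathcal N(\Delta)$ is the convex hull of the permutations of $(0,\dots,d-1)$. The exponents of the $f_j$ give $\mathcal N(g)+\Pi\subset L\Pi+[0,2\Omega]^d$. Subtracting support functions, we obtain
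\begin{equation}\label{eq:newton}
 \mathcal N(g)\subset(L-1)\Pi+[0,2\Omega]^d .
\end{equation}
In particular $\deg g\le(L-1)d^2/2+2d\Omega$. By the Fej\'er--Riesz theorem, $b(\theta)=|P(e^{i\theta})|^2$ for a polynomial $P$ of degree at most $\Omega$. Thus $\tr b(U)=\sum_{i,j}|P(U)_{ij}|^2$. By \eqref{eq:budget}, both $|g|^2$ and $|g|^2\tr b$ are sums of squared moduli of polynomials of degree at most $t$. Averaging over $s$ replaces each such square by the sum of the squared moduli of the homogeneous components. Hence $k,q\in\Sigma_t$.

The $\ell^1$ diameter of $\Pi$ is at most $2\sum_{j=0}^{d-1}|j-(d-1)/2|\le d^2/2$. By \eqref{eq:newton} and \eqref{eq:budget}, every frequency $\omega\in\mathbb Z^d$ of $k$ or $q$ on the diagonal torus satisfies $\sum\omega_i=0$ and $\sum|\omega_i|\le t$. By inclusion and exclusion, the symmetrization of $z^\omega$ is a linear combination of products $\prod_I\tr U^{n_I}$. Here $I$ runs over the blocks of a partition of $\{1,\dots,d\}$ and $n_I=\sum_{i\in I}\omega_i$. We have $\sum n_I=0$ and $\sum|n_I|\le t$. Since $U^{-1}=U^*$, each product lies in $\PP_{t/2}$ when $t$ is even.
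\end{proof}

\section{Cancellation and transport}\label{sec:transport}

For a bounded class function $p$ on $G$, a measure $\nu$ and a function $u$, write
\[
 A_p\nu(V)=\int_Gp(V^{-1}U)\,d\nu(U),\qquad
 A_pu(V)=A_p(u\mu)(V)=\int_Gu(VW)p(W)\,d\mu(W).
\]
These operators commute, because class functions commute under convolution. If $p$ is a probability density, then $A_p$ fixes constants, preserves integrals and does not increase the supremum norm.

\subsection{Removing the tail}
\begin{lemma}\label{lem:truncate}
Let $k,q,R,\beta$ be as in Lemma~\ref{lem:kernel}, and let $k'$ be the probability density proportional to $k\mathbf 1_{B_R}$. Suppose that $0\le\delta\le1$ and that a probability measure $\nu$ satisfies
\begin{equation}\label{eq:hyp}
 |A_k\nu-1|\le\delta,\qquad A_q\nu\le2\beta
\end{equation}
at every point. Then $u=A_{k'}\nu-1$ satisfies
\[
 \sup_G|u|\le\delta+4\beta,\qquad W_\infty(\nu,(1+u)\mu)\le R.
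\]
If $\delta+4\beta<1$, then $\cov(\nu)\le R$.
\end{lemma}

\begin{proof}
The mass $Z=\int_{B_R}k\,d\mu$ lies in $[1-\beta,1]$, and $k-q\le Zk'\le k$. Hence
\[
 1-\delta-2\beta\le A_{k'}\nu\le\frac{1+\delta}{1-\beta}\le1+\delta+4\beta .
\]
The measure $k'(V^{-1}U)\,d\nu(U)\,d\mu(V)$ has marginals $\nu$ and $(1+u)\mu$, and it is carried by $\{\rho(U,V)\le R\}$. If $\delta+4\beta<1$, then $A_{k'}\nu(V)>0$ for every $V$, so $\nu(VB_R)>0$.
\end{proof}

By translation invariance of $\Sigma_t$, condition \eqref{eq:hyp} holds for a $t$-design with relative error $\delta$. When $t$ is even, it holds with $\delta=0$ for an exact $(t/2)$-design.

The next lemma removes the remaining density $u$. Only the first moment of the kernel enters. The comparison of a boundary layer with the flux across it is familiar from the theory of uniformly spread measures; see Sodin and Tsirelson \cite{ST}.

\begin{lemma}\label{lem:correct}
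Let $p$ be a bounded class function that is a probability density. If $u$ is real, $\int u\,d\mu=0$ and $\norm u_\infty\le1/2$, then
\[
 W_\infty\bigl((1+u)\mu,(1+A_pu)\mu\bigr)\le2\norm u_\infty\int_G\rho\,p\,d\mu .
\]
\end{lemma}

\begin{proof}
Put $f_0=1+u$, $f_1=1+A_pu$ and $m=\int\rho\,p\,d\mu$. Let $r>2m\norm u_\infty$. As in \cite[proof of Proposition~3.2]{Muk}, we use Strassen's theorem \cite[Corollary~1.28]{Vi}. It gives a coupling within distance $r$ provided that $\int_Ef_0\,d\mu\le\int_{E_r}f_1\,d\mu$ for every compact set $E$, where $E_r$ is the closed $r$-neighbourhood of $E$.

Let $\psi=\max\{1-\rho(\cdot,E)/r,0\}$ and $S=\{0<\psi<1\}$. For $W\in G$, represent $W^{-1}$ by $e^{iH}$ with $H$ Hermitian and $\norm H_{\rm op}=\rho(W)$. The function $s\mapsto\psi(Ve^{isH})$ has Lipschitz constant at most $\rho(W)/r$. Its derivative vanishes almost everywhere on the set where it equals $0$ or $1$. Integrating over $0\le s\le1$ and over $V$ gives
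\[
 \int_G|\psi(V)-\psi(VW^{-1})|\,d\mu(V)\le\frac{\rho(W)}r\,\mu(S).
\]
Therefore
\[
 \int_G\psi\,(f_0-f_1)\,d\mu
 =\iint u(V)\bigl(\psi(V)-\psi(VW^{-1})\bigr)p(W)\,d\mu(V)\,d\mu(W)\le\tfrac12\mu(S).
\]
Both $f_0$ and $f_1$ are at least $1/2$, so
\[
 \int_{E_r}f_1\,d\mu-\int_Ef_0\,d\mu
 \ge\int_S\bigl((1-\psi)f_1+\psi f_0\bigr)\,d\mu-\int_G\psi\,(f_0-f_1)\,d\mu\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
Apply Lemma~\ref{lem:kernel} with $2t$ in place of $t$ and with $\beta=1/(8d)$. Then $R\le(1+C\eta_d)r_{2t}$ and $k,q\in\PP_t$. In particular $A_k\nu=1$. Lemma~\ref{lem:truncate} gives $W_\infty(\nu,(1+u)\mu)\le R$ with $|u|\le1/(2d)$. Moreover
\[
 A_ku=A_{k'}(A_k\nu-1)=0 .
\]
By Lemma~\ref{lem:correct}, $W_\infty((1+u)\mu,\mu)\le2R/d$. Adding the two distances proves \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:relative}]
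Apply Lemmas~\ref{lem:kernel} and~\ref{lem:truncate} with $\beta=(1-\delta)/5$. They give $\cov(\nu)\le R\le(1+C_\delta\eta_d)r_t$.
\end{proof}

\subsection{Successive averages}\label{sec:successive}
Give $\HH_t$ the inner product of $L^2(U(d))$. The formula $(\tau(U)g)(Y)=g(YU)$ defines a unitary representation on it. The map that sends a matrix $M$ to the polynomial $Y\mapsto\tr(Y^{\otimes t}M)$ is onto $\HH_t$, and it intertwines left multiplication by $U^{\otimes t}$ with $\tau(U)$. Hence $\tau$ is unitarily equivalent to a subrepresentation of $U^{\otimes t}\otimes I$.

Let $\zeta\in\HH_t$ represent evaluation at the identity. For an orthonormal basis $g_j$ of $\HH_t$ the sum $\sum|g_j|^2$ is constant, so $\norm\zeta^2=\dim\HH_t=\binom{t+D}{D}$. We have
\[
 |g(U)|^2=\bigl\langle(\tau\otimes\overline\tau)(U)\,g\otimes\overline g,\ \zeta\otimes\overline\zeta\bigr\rangle .
\]
Integrating against $\nu-\mu$ shows that every probability measure $\nu$ is a $t$-design with relative error
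\begin{equation}\label{eq:conversion}
 \binom{t+D}{D}\lambda_t(\nu)\le\bigl(e(1+t/D)\bigr)^D\lambda_t(\nu).
\end{equation}
Also $\lambda_s(\nu)\le\lambda_t(\nu)$ for $s\le t$, since $U\otimes\overline U$ contains the trivial representation.

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Put $\varepsilon=\max\{d^2/t,14\lambda_t(\nu)^{1/D}\}$. We may assume $\varepsilon\le1$. Choose $J\ge0$ with $\varepsilon\le2^{-J}<2\varepsilon$, and put $t_j=2^{J-j}d^2\le t$ for $0\le j\le J$. Since $d^2/D\le4/3$, estimate \eqref{eq:conversion} shows that $\nu$ is a $t_j$-design with relative error at most
\[
 (7\cdot2^{J-j})^D(2^{-J}/14)^D\le8^{-j-1}.
\]
Let $k_j$ be the kernel of Lemma~\ref{lem:kernel} for $t_j$ and $\beta=1/16$. Its radius satisfies $R_j\le C2^{j-J}$.

Lemma~\ref{lem:truncate}, applied to $k_0$, gives a function $u_0=A_{k_0'}\nu-1$ with $|u_0|\le1/2$ and $W_\infty(\nu,(1+u_0)\mu)\le R_0$. Define $u_{j+1}=A_{k_j}u_j$ for $0\le j\le J$. The averages commute, so $u_{j+1}$ is an average of $A_{k_j}\nu-1$. Thus $|u_{j+1}|\le8^{-j-1}$. We apply Lemma~\ref{lem:correct} at each step, and finally to $u_{J+1}$ with $p=1$. The result is
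\[
 W_\infty(\nu,\mu)\le R_0+4\sum_{j=0}^J8^{-j}R_j+2\pi\,8^{-J-1}\le C2^{-J}\le2C\varepsilon .
\]

For the second assertion, note that on $B_r$ every eigenangle is within $2r$ of $\theta_1$, and $|z_i-z_j|\le2r$. Weyl's formula gives $\mu(B_r)\le(2r/\pi)^{d-1}(2r)^{d(d-1)}\le(2r)^D$. Let $\nu$ be $\mu$ conditioned on $G\setminus B_r$. Then $\cov(\nu)\ge r$, and $\nu-\mu$ has total variation norm $2\mu(B_r)\le(3r)^D$. This norm bounds $\lambda_t(\nu)$ for every $t$.
\end{proof}

\section{Designs that miss a large ball}\label{sec:holes}

\subsection{Mass of a polynomial in a ball}
The density in Weyl's formula vanishes when two eigenvalues meet. We move some eigenvalues clockwise and the others anticlockwise. If they start in a short arc, they meet more often than a trigonometric polynomial of the given degree can vanish without being small.

\begin{proposition}\label{prop:L1}
Let $0<\eta<1$ and $r=(1-\eta)r_{2t}$. Every $p\in\PP_t$ satisfies
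\begin{equation}\label{eq:L1}
 \int_{B_r}|p|\,d\mu\le\bigl(2d^2(1-\eta)\bigr)^{d-1}
 \min\bigl\{1,\ e^{Cd\log d-\eta^2d^2/8}\bigr\}\int_G|p|\,d\mu .
\end{equation}
\end{proposition}

\begin{proof}
Fix a unitary $W$ and put
\[
 F(\theta)=p\bigl(W\operatorname{diag}(e^{i\theta_j})W^*\bigr)\prod_{i<j}4\sin^2\frac{\theta_i-\theta_j}2 .
\]
By Weyl's formula it suffices to prove the corresponding inequality for $F$ on the torus, and then to integrate over $W$. Each frequency $\omega$ of $F$ satisfies
\[
 \sum\omega_i=0,\qquad \sum|\omega_i|\le N:=2t+\frac{d^2}2=\frac{\pi d^2}{2r_{2t}} .
\]
Here $d^2/2$ is the bound for the $\ell^1$ diameter of $\Pi$ found in Section~\ref{sec:kernel}. There are at most $(N+1)^{d-1}$ such frequencies, so $\norm F_\infty\le(N+1)^{d-1}\norm F_1$ for normalized measure. The configurations contained in an arc of length $2r$ have measure at most $(2r/\pi)^{d-1}$. Since $(N+1)2r/\pi\le2d^2(1-\eta)$, it remains to prove that
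\begin{equation}\label{eq:pointwise}
 |F(\theta)|\le e^{Cd\log d-\eta^2d^2/8}\norm F_\infty
\end{equation}
whenever the real numbers $\theta_i$ lie in an interval of length $2r$. We may assume that they are distinct.

For $\sigma\in\{-1,1\}^d$, the function $f(s)=F(\theta+s\sigma)$ is a trigonometric polynomial of degree at most $N$. Hence $|f|\le e^{Ny}\norm F_\infty$ on the strip $|\operatorname{Im}s|\le y$. Each pair with $\sigma_i=1$ and $\sigma_j=-1$ contributes a factor with a double zero at $s=(\theta_j-\theta_i)/2$. For real $s_0$, the function $\tanh(\pi(s-s_0)/(4y))$ is holomorphic on the strip and vanishes there only at $s_0$. It has modulus one on the boundary, and its modulus tends to one at infinity. Divide $f$ by these functions, two for each pair, and apply the maximum principle for bounded functions on a strip. This gives
\[
 |F(\theta)|\le e^{Ny}\norm F_\infty\prod_{i<j,\ \sigma_i\ne\sigma_j}\tanh^2\frac{\pi|\theta_i-\theta_j|}{8y}.
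\]
A given pair has opposite signs for half of the choices of $\sigma$. Take the geometric mean over $\sigma$, and put $\kappa=\eta/4$, $y=\pi r\kappa/4$ and $\Gamma(x)=\log\coth x$. We obtain
\begin{equation}\label{eq:energy}
 |F(\theta)|\le\norm F_\infty\exp\Bigl(\frac{\pi^2}8(1-\eta)\kappa d^2-\mathcal E\Bigr),\qquad
 \mathcal E=\sum_{i<j}\Gamma\Bigl(\frac{|\theta_i-\theta_j|}{2r\kappa}\Bigr).
\end{equation}

To bound $\mathcal E$ from below, list the $\theta_i$ in increasing order. For $1\le n<d$ we have $\sum_{i\le d-n}(\theta_{i+n}-\theta_i)\le2rn$. The function $\Gamma$ is positive, decreasing and convex. Jensen's inequality and comparison with an integral give
\[
 \mathcal E\ge\sum_{n=1}^{d-1}(d-n)\,\Gamma\Bigl(\frac n{\kappa(d-n)}\Bigr)
 \ge\kappa d^2\int_{x_1}^\infty\frac{\Gamma(x)}{(1+\kappa x)^3}\,dx,\qquad x_1=\frac1{\kappa(d-1)} .
\]
In the integral over $1\le n\le d$ we substituted $x=n/(\kappa(d-n))$. The series $\Gamma(x)=2\sum_{j\ \rm odd}e^{-2jx}/j$ shows that $\int_0^\infty\Gamma=\pi^2/8$ and $\int_0^\infty x\Gamma(x)\,dx<2/3$. From $\Gamma(x)\le\log(1+1/x)$ we get $\int_0^{x_1}\Gamma\le x_1(1+\log d)$. Since $(1+\kappa x)^{-3}\ge1-3\kappa x$, we conclude that
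\[
 \mathcal E\ge\frac{\pi^2}8\kappa d^2-2\kappa^2d^2-2d(1+\log d).
\]
Finally $\pi^2\eta\kappa/8-2\kappa^2\ge\eta^2/8$, so \eqref{eq:energy} gives \eqref{eq:pointwise}.
\end{proof}

\subsection{Construction of the design}
We pass from this estimate to a measure by the duality behind Logan's phenomenon for band-limited functions \cite{DL}.

\begin{proof}[Proof of \eqref{eq:lower}]
The factor in \eqref{eq:L1} is at most $1/3$ if $1-\eta=1/(6d^2)$. It is also at most $1/3$ if $\eta=C\eta_d<1$ with $C$ large. Take
\[
 r=\max\{1/(6d^2),1-C\eta_d\}\,r_{2t}.
\]
The maximum is bounded below by an absolute constant, since $\eta_d\to0$. Put $O=G\setminus B_r$. For real $p\in\PP_t$ we then have
\[
 \Bigl|\int_{B_r}p\,d\mu\Bigr|\le\frac12\int_O|p|\,d\mu .
\]
By the Hahn--Banach theorem there is a real function $v$ on $O$, with $|v|\le1/2$, such that $\int_Ovp\,d\mu=\int_{B_r}p\,d\mu$ for all such $p$. Thus $(1+v)\mathbf 1_O\,\mu$ is a $t$-design, and it charges every nonempty open subset of $O$.

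The set $O$ is path connected. Indeed, $U\in O$ means that all gaps between cyclically consecutive eigenangles are smaller than $2\pi-2r$. This remains true while the gaps are moved linearly to $2\pi/d$, and the elements of $G$ with equal gaps form one conjugacy class. Seymour and Zaslavsky \cite{SZ} proved that, for a probability measure of full support on a path connected space, the mean of a continuous integrable map into $\mathbb R^n$ equals its unweighted average over some finite family of points. Apply this on $O$ to a real basis of $\PP_t$. We obtain a finite $t$-design with equal weights and with no point in $B_r$.
\end{proof}

\section{Sums of squares and traces of powers}\label{sec:squares}

\subsection{A trace inequality}
Functions in $\Sigma_t$ have little mass on a larger ball than the one in Proposition~\ref{prop:L1}. To see this, put
\[
 S_m(U)=\sum_{n=1}^m|\tr U^n|^2\in\Sigma_m .
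\]
For squares of class functions, the following bound is related to Kronig's identity, which expresses the kinetic energy of free fermions through the Fourier modes of their density. We need it without any invariance.

\begin{lemma}\label{lem:trace}
For $p\in\Sigma_t$ and $m\ge1$,
\[
 \int_GS_m\,p\,d\mu\le(t+md)\int_Gp\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $E_{ij}$ be the matrix units, and put $\partial_{ij}=\partial/\partial U_{ij}$. For a holomorphic function $f$ set
\[
 \LL_{ij}f(U)=\frac d{ds}\Big|_{s=0}f(e^{sE_{ij}}U)=\sum_lU_{jl}\,\partial_{il}f(U).
\]
These operators preserve each space $\HH_N$. Invariance of Haar measure gives $\LL_{ij}^*=\LL_{ji}$ there. Hence the operator
\[
 (T\Psi)_j=\sum_i\LL_{ij}\Psi_i
\]
on columns $\Psi\in(\HH_N)^d$ is self-adjoint for the inner product of $L^2(U(d))$. In the Fischer inner product on polynomials, $\partial_{jl}$ is adjoint to multiplication by $U_{jl}$. For that inner product,
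\[
 \langle T\Psi,\Psi\rangle=\sum_l\Bigl\lVert\sum_i\partial_{il}\Psi_i\Bigr\rVert^2\ge0 .
\]
So the eigenvalues of $T$ are nonnegative, and $T$ is nonnegative in $L^2(U(d))$ as well.

It suffices to treat $p=|g|^2$ with $g\in\HH_t$. Put $f=g\cdot(\det U)^m$ and $\Psi=fU^{-m}$. By Cramer's rule the entries of $\Psi$ are homogeneous polynomials of a common degree. Let $T$ act on each column. Since $\LL_{ij}U^{-m}=-\sum_{n=1}^mU^{-n}E_{ij}U^{n-m}$, we have
\[
 (T\Psi)_{jl}=\sum_i(\LL_{ij}f)(U^{-m})_{il}-f\sum_{n=1}^m\tr(U^{-n})\,(U^{n-m})_{jl}.
\]
Multiply by $\overline{\Psi_{jl}}$ and sum over $j$ and $l$. For unitary $U$ the rows of $U^{-m}$ are orthonormal, so the result is
\[
 \overline f\sum_i\LL_{ii}f-S_m|f|^2=(t+md-S_m)|g|^2 .
\]
Here we used Euler's identity for $f$, which is homogeneous of degree $t+md$. The integral of this expression is nonnegative.
\end{proof}

\begin{proposition}\label{prop:L2}
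Let $C\eta_d\le\eta<1$ and $r=(1-\eta)r_t$. Every $p\in\Sigma_t$ satisfies
\[
 \int_{B_r}p\,d\mu\le e^{-c\eta^4d^2}\int_Gp\,d\mu .
\]
\end{proposition}

\begin{proof}
Normalize $\int p\,d\mu=1$. For $m\ge1$ put $\alpha=d+t/m$. Since $S_m^jp\in\Sigma_{t+jm}$, repeated use of Lemma~\ref{lem:trace} gives
\[
 \int_G(S_m/m)^j\,p\,d\mu\le\alpha(\alpha+1)\cdots(\alpha+j-1)\qquad(j\ge1).
\]
Therefore $\int e^{sS_m/m}p\,d\mu\le(1-s)^{-\alpha}$ for $0\le s<1$. For $y\ge\alpha$, Markov's inequality with $s=1-\alpha/y$ yields
\begin{equation}\label{eq:gamma}
 \int_{\{S_m\ge my\}}p\,d\mu\le e^{-(y-\alpha)}(y/\alpha)^\alpha\le e^{-(y-\alpha)^2/(2y)} .
\end{equation}

We next bound $S_m$ from below on $B_r$. Put $Q=d^2+2t=\pi d^2/r_t$. Take the variable $X$ of Section~\ref{sec:kernel} with $h=\eta r_t/4$ and $\ell=\lceil\log(8/\eta)\rceil$, and let
\[
 m=\lceil\Omega\rceil\le\frac{14\,\ell\,Q}{\eta d^2}.
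\]
The function $w(\theta)=\Prob\{\dist(\theta-X,2\pi\mathbb Z)\le r+h\}$ is a trigonometric polynomial of degree at most $m$. It takes values in $[0,1]$ and has mean $(r+h)/\pi$, so $\sum|\widehat w(n)|^2\le(r+h)/\pi$. By \eqref{eq:window}, $w\ge1-\eta/8$ on $[-r,r]$. For $U\in B_r$ choose the phase so that all eigenangles lie in this interval. The Cauchy--Schwarz inequality gives
\[
 (1-\eta/4)d^2\le\bigl(\tr w(U)\bigr)^2\le\frac{r+h}\pi\bigl(d^2+2S_m(U)\bigr).
\]
Since $r+h=(1-3\eta/4)r_t$, we get $d^2+2S_m\ge(1+\eta/2)Q$. That is, $S_m\ge t+\eta Q/4$ on $B_r$.

The assumption $\eta\ge C\eta_d$ ensures that $112\,\ell\le\eta^2d$, and hence $md\le\eta Q/8$. With $y=(t+\eta Q/4)/m$ we have $y\le Q/m$ and $y-\alpha\ge\eta Q/(8m)$. Thus
\[
 \frac{(y-\alpha)^2}{2y}\ge\frac{\eta^2Q}{128\,m}\ge\frac{c\,\eta^3d^2}{\ell}\ge c'\eta^4d^2,
\]
and \eqref{eq:gamma} completes the proof.
\end{proof}

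\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:relative}]
Take $\eta=C_\delta\eta_d$, with $C_\delta\ge C$ so large that $e^{-c\eta^4d^2}\le\delta/2$ for all $d\ge2$. If $\eta\ge1$ there is nothing to prove. Otherwise let $r=(1-\eta)r_t$, and let $\nu$ be $\mu$ conditioned on $G\setminus B_r$. Apply Proposition~\ref{prop:L2} to $p\in\Sigma_t$ and to the function $1$. It gives
\[
 (1-\delta/2)\int_Gp\,d\mu\le\int_Gp\,d\nu\le(1-\delta/2)^{-1}\int_Gp\,d\mu .
\]
So $\nu$ has relative error at most $\delta$, and $\cov(\nu)\ge r$.
\end{proof}

\subsection{Estimation and additive error}
\begin{proof}[Proof of Theorem~\ref{thm:estimation}]
Take the kernel of Lemma~\ref{lem:kernel} with $\beta=e^{-c\eta^2d}$. If $c$ is small and the constant in the condition $\eta\ge C\eta_d$ is large, then $\beta\le1/2$ and $R\le(1+\eta)r_t$. We realize $k$ by the standard covariant measurement. Write $k=\sum_{j=1}^n|g_j|^2$ with $g_j\in\HH_t$, so that $(g_j)$ is a unit vector in $(\HH_t)^n$. By Section~\ref{sec:successive}, this space embeds isometrically in $(\mathbb C^d)^{\otimes t}$ tensored with an ancilla, in such a way that $\tau(U)$ becomes $U^{\otimes t}\otimes I$. Prepare $(g_j)$ and make the $t$ queries. The resulting state is the vector-valued function $Y\mapsto(g_j(YU))$. Measure $Y$ and return $\widehat U=Y^{-1}$. Then $\widehat U^{-1}U$ has density $k$, so $\rho(U,\widehat U)>R$ with probability at most $\beta$.

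For the converse, purify the algorithm and postpone all measurements to the end. Its final state $\psi(U)$ is a vector-valued homogeneous polynomial of degree $t$. The values of $\psi$ span a finite-dimensional space. On this space the final measurement has a positive semidefinite density $M_V$ with respect to its trace, which is a finite measure $\xi$ on $G$. The output therefore has density
\[
 p_V(U)=\langle M_V\psi(U),\psi(U)\rangle
\]
with respect to $d\xi(V)$, and $p_V\in\Sigma_t$. Let $r=(1-\eta)r_t$. By translation invariance and Proposition~\ref{prop:L2}, the probability of success is
\[
 \int_G\int_{VB_r}p_V\,d\mu\,d\xi(V)\le e^{-c\eta^4d^2}\int_G\int_Gp_V\,d\mu\,d\xi(V)=e^{-c\eta^4d^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diamond}]
Run the parallel estimator on a unitary $U$ with law $\nu$. If $U$ had law $\mu$, the output would have law $\mu$. The two output laws arise from the same measurement, applied after $\Phi_\nu$ and after $\Phi_\mu$. They therefore differ by at most $\delta/2$ on every set. We can thus couple $\widehat U$ with a variable $V$ of law $\mu$ so that $\Prob\{V\ne\widehat U\}\le\delta/2$. The pair $(U,V)$ is the required coupling.
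\end{proof}

\end{document}
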